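\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Mean field limit of filaments and global controllability of the 3D MHD equations by a localized mechanical force}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The 3D incompressible MHD equations on the torus are shown to be globally approximately controllable, in any time, by a force which enters only the momentum equation and is supported in an arbitrary open set. With positive resistivity, every smooth state with nonzero magnetic field can be steered close, in every Sobolev norm, to any smooth state with the same mean magnetic field. With zero resistivity the same holds with the magnetic potential measured in $C^\alpha$, $\alpha<1$. The only further obstruction is then the helicity, and it is present exactly when the mean field vanishes and $\alpha>1/2$. The target field is built as a mean field limit of closed filaments, described as $1$-currents.
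\end{abstract}

\section{Introduction}

Bessaih, Coghi and Flandoli \cite{BCF} treat a divergence free vector field as a $1$-current which is pushed forward by a flow. They reach smooth fields from $N$ closed filaments of strength $1/N$ by two successive limits, in $N$ and in the core size, with no uniformity between the two. Their aim is to approximate the Euler equations. We use this idea for another purpose: to show that the magnetic field of a conducting fluid can be driven to a prescribed configuration just by stirring the fluid in a small region. Filaments help because they can be produced, moved and linked one at a time.

The system under study is, on $\T^3=\mathbb{R}^3/\Z^3$,
\begin{equation}\label{mhd}
\begin{cases}
\partial_t v+(v\cdot\nabla)v-(B\cdot\nabla)B+\nabla p=\nu\Delta v+f,\\
\partial_t B+(v\cdot\nabla)B-(B\cdot\nabla)v=\eta\Delta B,\\
\nabla\cdot v=\nabla\cdot B=0,\qquad (v,B)(0)=(v_0,B_0),
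\end{cases}
\end{equation}
where $v$ is the velocity, $B$ the magnetic field, $\nu\ge0$ the viscosity and $\eta\ge0$ the resistivity. The control $f$ is supported in a given nonempty open set $\OO$. No control appears in the second equation. Given $T>0$ and a state $(v_1,B_1)$, we ask whether $f$ can be chosen so that the solution stays smooth up to time $T$ and ends close to $(v_1,B_1)$.

Some obstructions are evident. If $B_0=0$ then $B$ remains zero, and the mean of $B$ is always conserved. If $\eta=0$ the field is frozen into the fluid:
\begin{equation}\label{frozen}
B(t)=\varphi^t_\sharp B_0,
\end{equation}
where $\varphi^t$ is the flow of $v$. Hence all knots and links of the field lines persist, and for fields with zero mean so does the helicity $\int B\cdot\operatorname{curl}^{-1}B$. In two dimensions the answer is negative even for $\eta>0$, because the flux function obeys a maximum principle \cite{Zel}.

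We recall what is known. For $B=0$ the question goes back to J.-L. Lions \cite{Lions}. It was answered for the Euler equations by Coron \cite{Coron} and Glass \cite{Glass}, and for the Navier--Stokes equations without walls in \cite{CF,FI}. For MHD there are local results \cite{BHPS,Badra} and global ones \cite{RW1,KNV,RW2}. These works act on the magnetic field directly, through a source in its equation or through its boundary values. We know of no global result for \eqref{mhd}, where this is not allowed.

By \eqref{frozen}, the problem is tied to the orbits of the group of volume preserving diffeomorphisms. Taylor's hypothesis \cite{Taylor} is that helicity is the only topological constraint which survives in a turbulent plasma; its survival was proved in \cite{FL}. Helicity is also the only invariant of the group with a regular derivative \cite{EPT,Kud,KPY}. Arnold and Khesin \cite[Section I.9]{AK} conjectured that some orbit is somewhere dense in its helicity level for some topology, and Cardona, Chaidez and Torres de Lizaur \cite{CCT} showed that this fails in $C^1$ for nonvanishing fields. A control theorem needs more than the conjecture asks, since $B_0$ is prescribed. We have to find the closure of \emph{every} orbit, whatever the zeros and the closed lines of $B_0$, and with or without a mean field.

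Our main result is Theorem \ref{main}. It says that the evident obstructions are the only ones. Let $B_0\neq0$ and let $B_1$ have the same mean. If $\eta>0$, the state $(v_1,B_1)$ can be approached at time $T$ in every Sobolev norm. If $\eta=0$, it can be approached with the magnetic potential measured in $C^\alpha$, $\alpha<1$, under the sole condition that the helicities agree when the mean is zero and $\alpha>1/2$. The proof has two parts. The first one, Theorem \ref{orbits}, gives volume preserving diffeomorphisms $\varphi_n$ such that
\begin{equation}\label{kin}
(\varphi_n)_\sharp B_0\to B_1 .
\end{equation}
In particular the property conjectured by Arnold and Khesin holds for every nonzero field. The second part shows that any such diffeomorphism can be applied to the magnetic field by a localized force, in an arbitrarily short time.

To prove \eqref{kin} we squeeze $B_0$ into a network of tubes, insert filaments in the empty space between them, and let the number of filaments grow. Since diffeomorphisms act continuously in weak topologies, a limit can be taken after each operation, and no uniform estimate along the whole construction is needed. Besides \cite{BCF}, we borrow the following ideas. Averaging by fine rearrangements comes from two dimensional mixing \cite{Shn}, and laminates are used for ideal MHD in \cite{FLS}. That antiparallel tubes can be reconnected without changing helicity is familiar in the physical literature \cite{LRS}. The second part uses Coron's return method \cite{Coron,CF}, and is related to the control of Lagrangian flows in \cite{Ner}.

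Section \ref{secnot} fixes the notation. In Section \ref{secvol} we prove that the volume constraint has no effect on the closure of an orbit. Section \ref{secmf} contains the construction with filaments and the proof of \eqref{kin}. In Section \ref{seccontrol} we return to \eqref{mhd} and conclude with Theorem \ref{main}.

\section{Notations and definitions}\label{secnot}

\subsection{Spaces of currents}

Until Section \ref{seccontrol}, $M$ is a closed connected oriented Riemannian $3$-manifold with volume form $\mu_0$. All fields, forms and maps are smooth. A divergence free field $B$ is identified with the closed $2$-form $\xi=i_B\mu_0$ and with the $1$-current $\theta\mapsto\int\theta\wedge\xi$. We call $\xi$ a \emph{field}.

If $\xi,\xi'$ are cohomologous and $\beta$ is the coexact primitive of $\xi-\xi'$, we set
\[
d_\alpha(\xi,\xi')=\|\beta\|_{C^\alpha},\qquad 0<\alpha<1 .
\]
On $\T^3$ two fields are cohomologous when they have the same mean, and $\beta$ is given by the Biot--Savart law. By Schauder estimates, $d_\alpha$ is equivalent to the infimum of the $C^\alpha$ norms of all primitives. Hence diffeomorphisms act continuously for $d_\alpha$.

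We write $\xi_n\wto\xi$ if the fields $\xi_n$ are cohomologous to the field $\xi$, are bounded in $L^\infty$, and converge to $\xi$ as currents. The coexact primitives of $\xi_n-\xi$ are then bounded in $W^{1,r}$ for all $r<\infty$, so that
\begin{equation}\label{compact}
\xi_n\wto\xi\quad\Longrightarrow\quad d_\alpha(\xi_n,\xi)\to0\quad\text{for all }\alpha<1 .
\end{equation}

The helicity of an exact field $\xi=d\beta$ is $\HH(\xi)=\int\beta\wedge\xi$. Two fields $\xi_0,\xi_1$ are \emph{compatible} if there is a $1$-form $w$ with
\begin{equation}\label{compatible}
dw=\xi_1-\xi_0,\qquad \int w\wedge(\xi_0+\xi_1)=0 .
\end{equation}
For exact fields the integral equals $\HH(\xi_1)-\HH(\xi_0)$. Two cohomologous fields which are not exact are always compatible: by Poincar\'e duality the integral can be made zero by adding a closed form to $w$.

\subsection{Push-forward}

Let $\D$ be the group of diffeomorphisms of $M$ isotopic to the identity, and $\D_\mu$ the subgroup preserving a volume form $\mu$. The push-forward of a field is $\varphi_\sharp\xi=(\varphi^{-1})^*\xi$. We use two classical results.

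\emph{Moser's theorem} \cite{Moser}. Two volume forms with the same total mass differ by an element of $\D$. Moreover every element of $\D_\mu$ is the time one map of a time dependent field which preserves $\mu$.

\emph{The disc theorem} \cite{Palais}, \cite[Chapter 8]{Hirsch}. Two orientation preserving embeddings of a finite disjoint union of closed cubes into a connected open set $V\subset M$ differ by an isotopy with compact support in $V$.

\begin{definition}
A set $\K$ of fields is \emph{stable} if it is invariant under $\D_{\mu_0}$ and if $\xi_n\in\K$, $\xi_n\wto\xi$ imply $\xi\in\K$.
\end{definition}

By \eqref{compact}, the closure of an orbit of $\D_{\mu_0}$ with respect to $d_\alpha$ is stable.

\begin{lemma}\label{weak}
Let $\xi_n\wto\xi$, and let $F_n:M\to M$ have uniformly bounded derivatives and converge uniformly to the identity. Then $F_n^*\xi_n\wto\xi$.
\end{lemma}

\begin{proof}
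The forms $F_n^*\xi_n$ are bounded. Write $\xi_n=\xi+d\beta_n$ with $\beta_n\to0$ uniformly. Then $F_n^*\beta_n\to0$ uniformly. Locally $\xi=d\beta$, and $F_n^*\beta=DF_n^T\,\beta\circ F_n\to\beta$ weakly, because $DF_n$ converges weakly to the identity matrix.
\end{proof}

A \emph{box} is an open set which is a product of intervals in coordinates $(x,y,z)$ defined near its closure. Fix a smooth nondecreasing odd function $g$ such that
\[
g(t+1)=g(t)+1,\qquad g=0\text{ on }[-\tfrac13,\tfrac13],\qquad g'>0\text{ on }(\tfrac13,\tfrac23),
\]
and set $g_\ell(t)=\ell g(t/\ell)$. Fix also a nonincreasing $\chi_0$, equal to $1$ on $[0,1/8]$ and to $0$ on $[1/4,\infty)$. We need two kinds of maps, supported in a box $Q$, which we call \emph{collapses}. The first is
\begin{equation}\label{C1}
F(x,y,z)=\big(x+\chi(y,z)(G(x)-x),\,y,\,z\big),
\end{equation}
where $0\le\chi\le1$ is a cutoff and $G$ is nondecreasing and equal to the identity near the ends of its interval. Given a compact box $Q'\subset Q$, we can choose $G-x=O(\ell)$ and $G'=O(1)$ so that $F=(g_\ell(x),y,z)$ near $Q'$. The second is, with $p=(x,y)$,
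\begin{equation}\label{C2}
F(p,z)=\Big(q+\big[1-m(z)\chi_0(|p-q|/\lambda)\big](p-q),\,z\Big),
\end{equation}
where $0\le m\le1$ is a cutoff with $|m'|\le C/\lambda$. It has rank one, so that $F^*\xi=0$, where $m=1$ and $|p-q|\le\lambda/8$.

Any compact embedded arc $L$ is a coordinate segment in some box. So \eqref{C2} gives a \emph{collapse along $L$}, which is supported within $O(\lambda)$ of $L$ and makes every field vanish near $L$.

Replacing $\chi$ or $m$ by $s\chi$ or $sm$, $0\le s<1$, we see that collapses are $C^\infty$ limits of elements of $\D$. The above families satisfy the assumptions of Lemma \ref{weak} as $\ell\to0$ or $\lambda\to0$.

\subsection{Filaments}

A \emph{plate} $P$ is a positively oriented embedded copy of $[-\frac13,\frac13]^2\times[\frac14,\frac34]$, with coordinates $(p,t)=(p_1,p_2,t)$. Fix $\kappa(p)=\kappa_0(p_1)\kappa_0(p_2)$, where $\kappa_0$ is even, supported in $(-\frac13,\frac13)$ and equal to $1$ on $[-\frac14,\frac14]$. Set
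\[
\varrho_P=\kappa(p)\,g'(t)\,dt\ \text{ in }P,\qquad \varrho_P=0\ \text{ elsewhere.}
\]
The field $d\varrho_P$ is a closed \emph{filament} of strength one, with a smooth core running along the rim of $P$. The reflection $p_1\mapsto-p_1$ does not change $\varrho_P$, so the orientation of the coordinates is no restriction. The \emph{reversed} plate, with coordinates $(-p_1,p_2,1-t)$, carries $-\varrho_P$.

A field $\xi$ is \emph{straight} in $P$ if there $\xi=b(p)\,dp_1\wedge dp_2$ with $b$ supported in $[-\frac16,\frac16]^2$. Its \emph{flux} is $\int b=\int\varrho_P\wedge\xi$. Reversing the plate changes the sign of the flux.

For $0\le j<N$ let $P^j\subset P$ be the plate with coordinates $(p,Ng(t)-j)$. These plates are disjoint. A field which is straight in $P$ is straight in each of them, with the same flux. Since $g'$ is periodic with mean one, we have the elementary mean field limit
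\begin{equation}\label{split}
\frac1N\sum_{j=0}^{N-1}d\varrho_{P^j}=g'(Ng(t))\,d\varrho_P\ \wto\ d\varrho_P\qquad\text{as }N\to\infty .
\end{equation}

\section{Lagrangian dynamics without the volume constraint}\label{secvol}

In this section and the next, $\K$ is a stable set. All volume forms have the same total mass as $\mu_0$. Given $\mu$, choose $\varphi\in\D$ with $\varphi^*\mu_0=\mu$ and set $\K_\mu=\varphi^*\K$. This set does not depend on the choice of $\varphi$, it is closed under $\wto$, and
\begin{equation}\label{cov}
\psi^*\K_\mu=\K_{\psi^*\mu},\qquad\psi\in\D .
\end{equation}
We are going to prove that $\K_\mu$ does not depend on $\mu$. The reason is that mass can be carried through thin channels in which the field is very weak.

\subsection{Transport of mass along channels}

Fix a $\Z^2$-periodic function $k\ge0$ with mean one, supported within distance $1/8$ of $\Z^2$, and let $C_0=\max k$. For a compact box $Q'$ inside a box $Q$, the \emph{channels} are
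\[
E_\lambda=\{(p,z)\in Q':\ \operatorname{dist}(p,\lambda\Z^2)\le\lambda/8\}.
\]

\begin{lemma}\label{transport}
Let $\mu=\rho\,dx\,dy\,dz$ in $Q$. Let $\Theta$ be supported in $Q'$, with
\begin{equation}\label{small}
C_0|\partial_z\Theta|\le\tfrac12\inf\rho ,
\end{equation}
and let $\mu'=\mu+\partial_z\Theta\,dx\,dy\,dz$. Assume that there are $\xi_\lambda\in\K_\mu$ such that $\xi_\lambda\wto\xi$ as $\lambda\to0$ and $|\xi_\lambda|\le C\lambda$ on $E_\lambda$. Then $\xi\in\K_{\mu'}$.
\end{lemma}

\begin{proof}
Define $F_\lambda(p,z)=(p,Z(p,z))$ by
\[
\int_z^{Z}\rho(p,s)\,ds=k(p/\lambda)\,\Theta(p,z).
\]
By \eqref{small}, $F_\lambda\in\D$. It is the identity outside $E_\lambda$ and maps each vertical segment of $E_\lambda$ onto itself. The form $\mu_\lambda=F_\lambda^*\mu$ has density $\rho_\lambda=\rho+k(p/\lambda)\partial_z\Theta$.

We have $|\nabla Z|\le C/\lambda$, and the pull-back of a $2$-form contains at most one factor $dZ$. Hence $F_\lambda^*\xi_\lambda$ is bounded. The homotopy formula gives
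\[
F_\lambda^*\xi_\lambda-\xi_\lambda=d\int_z^{Z}(i_{\partial_z}\xi_\lambda)(p,s)\,ds ,
\]
and the integral is $O(\lambda)$. Thus $F_\lambda^*\xi_\lambda\in\K_{\mu_\lambda}$ and $F_\lambda^*\xi_\lambda\wto\xi$.

It remains to replace $\mu_\lambda$ by $\mu'$, whose density we call $\rho'$. Write $k-1=\partial_1k_1+\partial_2k_2$ with periodic $k_1,k_2$. Then $\rho_\lambda-\rho'=\operatorname{div}V_\lambda$, where
\[
V_\lambda=\lambda\big(k_1\partial_z\Theta,\ k_2\partial_z\Theta,\ -k_1\partial_x\Theta-k_2\partial_y\Theta\big)
\]
and $k_1,k_2$ are evaluated at $p/\lambda$. The time dependent vector field $-V_\lambda/(\rho'+s(\rho_\lambda-\rho'))$, $s\in[0,1]$, is $O(\lambda)$ and has uniformly bounded derivatives. Its time one map $\Psi_\lambda$ satisfies $\Psi_\lambda^*\mu_\lambda=\mu'$. By \eqref{cov}, $\Psi_\lambda^*F_\lambda^*\xi_\lambda\in\K_{\mu'}$, and by Lemma \ref{weak} these fields converge to $\xi$.
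\end{proof}

Condition \eqref{small} can always be met by \emph{subdivision}. Suppose that $\mu'-\mu=d\sigma$. By a partition of unity, $d\sigma$ is a finite sum of terms $\partial_i\Theta\,dx\,dy\,dz$, in boxes which can be chosen as small as we like around the points of $\supp\sigma$. Add $1/n$ times each term in turn, and repeat this $n$ times. We go from $\mu$ to $\mu'$ through forms which stay within $O(1/n)$ of the segment between them. For large $n$, every step satisfies \eqref{small} in the corresponding coordinate direction.

\subsection{Invariance under all diffeomorphisms}

We first work away from the zeros of the field.

\begin{lemma}\label{good}
Let $\xi\in\K_\mu$. If $\psi$ is isotopic to the identity through diffeomorphisms supported in a compact subset of $\{\xi\ne0\}$, then $\psi^*\xi\in\K_\mu$.
\end{lemma}

\begin{proof}
Let $\mu'=(\psi^{-1})^*\mu$. By \eqref{cov} we have to show that $\xi\in\K_{\mu'}$. The homotopy formula gives $\mu'-\mu=d\sigma$ with $\supp\sigma\subset\{\xi\neq0\}$. Near a point where $\xi\ne0$ there are coordinates in which $\xi=dy\wedge dz$. By subdivision, it is enough to consider one step $\rho\mapsto\rho+\partial_i\Theta$ in such a box.

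Maps of the form $(X(x,y,z),y,z)$ preserve $\xi$. Hence mass can be moved freely along the $x$-lines of the box, which settles the case of $\partial_x\Theta$. The other two cases are symmetric, and we treat $\partial_z\Theta$. Let $c=\inf\rho$. Move the excess mass $\rho-c$ along the $x$-lines away from $Q'$, to be moved back at the end. So we may assume that $\rho=c$ near $Q'$.

Let $m(z)$ be a cutoff equal to $1$ on the projection of $Q'$ and supported close to it. Let $j_0$ be a zero of the Bessel function $J_0$. For each $q\in\lambda\Z^2$ whose channel meets $Q'$, rotate $p=(x,y)$ around $q$ by the angle
\[
j_0\,m(z)\,\chi_0(|p-q|/\lambda)\,\sin(z/\ell).
\]
This defines $R_\ell\in\D_\mu$, and $R_\ell^*\xi=d(y\circ R_\ell)\wedge dz$ in the box. Only horizontal derivatives of $R_\ell$ occur here, so these fields are bounded uniformly in $\ell$ and $\lambda$. The averages in $\theta$ of $\cos(a\sin\theta)$ and $\sin(a\sin\theta)$ are $J_0(a)$ and $0$. Letting $\ell\to0$ we obtain the element $\xi_\lambda=dY_\lambda\wedge dz$ of $\K_\mu$, where
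\[
Y_\lambda=q_2+J_0\big(j_0\,m(z)\,\chi_0(|p-q|/\lambda)\big)\,(y-q_2)
\]
in the discs $|p-q|\le\lambda/4$ and $Y_\lambda=y$ elsewhere. Now $\xi_\lambda=0$ on $E_\lambda$, and $\xi_\lambda\wto\xi$ because $Y_\lambda-y=O(\lambda)$. Lemma \ref{transport} completes the proof.
\end{proof}

\begin{theorem}\label{diff}
A stable set is invariant under pull-back by all elements of $\D$ and by all collapses.
\end{theorem}

\begin{proof}
By \eqref{cov} and closedness, it suffices to prove $\K_\mu\subset\K_{\mu'}$ for all $\mu,\mu'$. By subdivision we may assume that $\mu'$ is as in Lemma \ref{transport}. Let $\xi\in\K_\mu$, let $A>0$ be a Lipschitz constant of $\xi$ in $Q$, and let $m$ be as in the previous proof. Take $0\le\chi_1\le1$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Around each $q\in\lambda\Z^2$ whose channel meets $Q'$, perform the collapse \eqref{C2} with the cutoff
\[
m_q(z)=m(z)\,\chi_1\Big(\frac{|\xi(q,z)|}{A\lambda}\Big),\qquad |m_q'|\le C/\lambda .
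\]
Call $F_\lambda$ the resulting map. On its support $|\xi|\ge3A\lambda/4$. Lemma \ref{good} applies to the diffeomorphisms with cutoffs $sm_q$, and letting $s\to1$ we get $\xi_\lambda=F_\lambda^*\xi\in\K_\mu$. By Lemma \ref{weak}, $\xi_\lambda\wto\xi$.

Consider a point of $E_\lambda$. If $|\xi(q,z)|>2A\lambda$, then $F_\lambda$ has rank one there and $\xi_\lambda=0$. Otherwise $|\xi\circ F_\lambda|\le3A\lambda$, hence $|\xi_\lambda|\le C\lambda$. Lemma \ref{transport} gives $\xi\in\K_{\mu'}$.
\end{proof}

\section{Mean field result for frozen-in fields}\label{secmf}

From now on Theorem \ref{diff} is used without mention. Note that if $\xi\neq0$ and $\xi_n\wto\xi$, then $\xi_n\ne0$ for large $n$.

\subsection{Creation of filaments}

\begin{lemma}\label{create}
Let $0\neq\xi\in\K$ vanish near a plate $P$. Then $\xi+\gamma\,d\varrho_P\in\K$ for all $\gamma\in\mathbb{R}$.
\end{lemma}

\begin{proof}
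Choose a box $Q=(-3,3)^3$, disjoint from $P$, in which $\xi=c\,dx\wedge dy$ with $c\ne0$. It suffices to prove the claim for $|\gamma|\le\gamma_0$, with $\gamma_0>0$ depending only on $c$. Indeed we can then add the $N$ filaments in \eqref{split} one after the other, with strength $\gamma/N$, and let $N\to\infty$.

\emph{Step 1: a filament inside $Q$.} Let $\xi_\epsilon=c\,dx\wedge d(y+a_\epsilon)$ be obtained from $\xi$ by a collapse \eqref{C1} in the variable $y$, where
\[
a_\epsilon=\chi(x,z)(G_\epsilon(y)-y).
\]
Here $\chi=1$ on $[-1,1]^2$ and $\supp\chi\subset[-2,2]^2$. The function $G_\epsilon$ has bounded derivative, vanishes for $|y|\le\epsilon$ and equals $y$ for $|y|\ge2\epsilon$. Then $\xi_\epsilon\wto\xi$, and $\xi_\epsilon$ vanishes near the plate $P_\epsilon$ with coordinates $(p_1,p_2,t)=(y/\epsilon,z,x)$. Moreover
\[
\xi_\epsilon+\gamma\,d\varrho_{P_\epsilon}=c\,dx\wedge d(y+a),\qquad \supp a\subset[-2,2]^3,\qquad|\partial_za|\le C(\epsilon+|\gamma/c|).
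\]
Fix $\zeta\in C_c^\infty(Q)$ with $|\partial_y\zeta|\le1/2$ and with $\partial_z\zeta$ equal to a constant $\delta>0$ on $[-2,2]^3$. Take $\epsilon$ and $\gamma_0$ so small that $2|\partial_za|<\delta$. Choose periodic functions $h_1$ of mean zero and $h_2$ of mean one, such that $|h_1|\le1$, $0\le h_2\le2$, and $|h_1|=1$ on $\supp h_2$. Set
\[
\Psi=y+h_1(x/\ell)\,\zeta+h_2(x/\ell)\,a .
\]

Join $y$ to $\Psi$ by a path $\Psi_s$, switching on linearly first the second term and then the third. The gradient $\nabla'\Psi_s$ in the variables $(y,z)$ never vanishes. Indeed $\partial_z\Psi_s\neq0$ on the support of the third term while that term is being switched on, and $\partial_y\Psi_s\ge1/2$ in all other cases. The flow $F_s$ of the compactly supported field $-\partial_s\Psi_s\,\nabla'\Psi_s/|\nabla'\Psi_s|^2$ preserves $x$ and satisfies $\Psi_s\circ F_s=y$. Hence $c\,dx\wedge d\Psi$, extended by $\xi$ outside $Q$, belongs to $\K$. This field contains no $x$-derivative of $\Psi$, so it stays bounded as $\ell\to0$. Its limit is $c\,dx\wedge d(y+a)$, and therefore $\xi_\epsilon+\gamma\,d\varrho_{P_\epsilon}\in\K$.

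\emph{Step 2: moving the filament.} Join $\partial P_\epsilon$ to $\partial P$ by an arc $L$ which avoids $\supp\varrho_{P_\epsilon}$, and let $F_\lambda$ be the collapse along $L$. For small $\lambda$ we get $F_\lambda^*\xi_\epsilon+\gamma\,d\varrho_{P_\epsilon}\in\K$. The field $F_\lambda^*\xi_\epsilon$ vanishes on a connected open set $V$ containing $P_\epsilon\cup L\cup P$. By the disc theorem, an isotopy supported in $V$ takes $P_\epsilon$ to $P$. So $F_\lambda^*\xi_\epsilon+\gamma\,d\varrho_P\in\K$. Let $\lambda\to0$ and then $\epsilon\to0$.
\end{proof}

The next lemma allows any change of the field which preserves a first integral. It includes the reconnection of antiparallel tubes.

\begin{lemma}\label{integral}
Let $0\ne\xi\in\K$. Let $U$ be an open subset of a box, and let $x$ be one of the coordinates. If $dx\wedge\xi=0$ in $U$, then $\xi+d(a\,dx)\in\K$ for all $a\in C_c^\infty(U)$.
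\end{lemma}

\begin{proof}
Mollify $a$ in $(y,z)$ with a rescaled and normalized copy of $\kappa$, take Riemann sums, and use a partition of unity in $x$. This shows that $a$ is a $C^1$ limit of finite sums of terms
\[
c(x)\,\kappa\big(((y,z)-q)/r\big),
\]
each supported in the interior of a compact box $Q'\subset U$. We can add these terms one at a time, since each addition keeps the condition $dx\wedge\xi=0$ in $U$. By multiplying them by factors arbitrarily close to $1$, we also ensure that no intermediate field is zero. So let $a$ be one such term.

Let $F_\ell$ be a collapse \eqref{C1}, supported in $U$ and equal to $(g_\ell(x),y,z)$ near $Q'$. Since $\xi$ is a multiple of $dx$, the field $F_\ell^*\xi$ vanishes near $Q'$ on the slabs $|x-j\ell|\le\ell/3$, $j\in\Z$. In each slab with $c(j\ell)\ne0$ take the plate $P_j$ with coordinates $p=((y,z)-q)/r$, $t=x/\ell-j+1/2$. By Lemma \ref{create},
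\[
F_\ell^*\xi+\sum_j\ell\,c(j\ell)\,d\varrho_{P_j}\in\K .
\]
In the $j$-th slab the sum equals $c(j\ell)\,g'(x/\ell+\frac12)\,d\kappa\wedge dx$. It is bounded and converges weakly to $d(a\,dx)$ as $\ell\to0$.
\end{proof}

\subsection{Linking filaments with the field}

A filament around a straight tube changes the helicity. Several filaments of equal strength can nevertheless be added, provided that the total flux they surround is zero.

\begin{lemma}\label{link}
Let $0\neq\xi\in\K$ be straight in the disjoint plates $P_1,\dots,P_n$, with fluxes whose sum is zero. Then $\xi+\gamma\sum_jd\varrho_{P_j}\in\K$ for all $\gamma\in\mathbb{R}$.
\end{lemma}

\begin{proof}
By the disc theorem there is a box, with coordinates $(p,t)$, in which $P_j$ is the standard plate translated by $(j,0,0)$. Collapse along the segment
\[
L=\{0\le p_1\le n+1,\ p_2=\tfrac14,\ t=\tfrac12\}.
\]
This segment crosses the plates where $\xi=0$, so a thin collapse does not change $\xi$ in the plates. It is enough to prove the claim for the collapsed field, still called $\xi$, and then to let the thickness of the collapse go to zero.

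Let $\Sigma$ be the union of the open squares which are the bases of the plates and of a thin open strip around the projection of $L$. It is connected. For a short open interval $I$ around $1/2$ we have
\[
\xi=b(p)\,dp_1\wedge dp_2\quad\text{in }\Sigma\times I,\qquad b\in C_c^\infty(\Sigma),\qquad\int b=0 .
\]
Choose a connected open set $\Sigma'$ with $\supp b\subset\Sigma'\Subset\Sigma$, and $\tilde\kappa\in C_c^\infty(\Sigma)$ equal to $1$ on $\Sigma'$. Since $\int b=0$, we can write
\[
b\,dp_1\wedge dp_2=d(\beta_1dp_1+\beta_2dp_2),\qquad\beta_1,\beta_2\in C_c^\infty(\Sigma').
\]
Take open intervals $1/2\in I_2\Subset I_1\Subset I$, and cutoffs $\phi_1\in C_c^\infty(I)$, $\phi_2\in C_c^\infty(I_1)$ with $\phi_i=1$ on $I_i$. Let $h(t)\,dt$ be a copy of $g'(t)\,dt|_{[1/4,3/4]}$, shrunk affinely around $1/2$ so as to be supported in $I_2$. Denote by $\kappa_j$ the translates of $\kappa$. We apply Lemma \ref{integral} six times.
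\begin{enumerate}
\item Subtract $d(\phi_1\beta_1dp_1)$, with $U=\Sigma\times I$. In $\Sigma\times I_1$ the field is now $d(\beta_2dp_2)$.
\item Subtract $d(\phi_2\beta_2dp_2)$, with $U=\Sigma\times I_1$. In $\Sigma\times I_2$ the field is now zero.
\item Add $\gamma\,d(\tilde\kappa h\,dt)$, with $U=\Sigma\times I_2$. This term vanishes over $\Sigma'$.
\item Add back $d(\phi_2\beta_2dp_2)$, with $U=\Sigma'\times I_1$, where the field is $d((1-\phi_2)\beta_2dp_2)$.
\item Add back $d(\phi_1\beta_1dp_1)$, with $U=\Sigma'\times I$, where the field is $\xi-d(\phi_1\beta_1dp_1)$.
\item Add $\gamma\,d((\sum_j\kappa_j-\tilde\kappa)h\,dt)$, with $U=(\Sigma\setminus\supp b)\times I$, where the field is $\gamma\,d(\tilde\kappa h\,dt)$.
\end{enumerate}
None of the intermediate fields is zero, because $\xi$ does not vanish identically outside $\Sigma\times I$. This follows from straightness if $b\neq0$, and from $\xi\ne0$ if $b=0$.

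We have obtained $\xi+\gamma\sum_jd(\kappa_jh\,dt)\in\K$. Finally, in each plate apply a diffeomorphism $(p,t)\mapsto(p,\tau(p,t))$ which, for $p\in\supp\kappa_j$, pulls $h\,dt$ back to $g'\,dt$. Such a map does not change a straight field.
\end{proof}

\subsection{Mean field result}

Helicity will be stored temporarily in small Hopf links. In a coordinate ball $D$ choose a small affine plate $S'$. The filament $d\varrho_{S'}$ has straight sides, so across one of them we can place a plate $S\subset D$ in which $d\varrho_{S'}$ is straight with flux $1$. We also arrange that its density $b$ is supported in $[-\frac1{12},\frac1{12}]^2$. Set
\[
\Lambda_D(s)=d\varrho_S+s\,d\varrho_{S'} .
\]

\begin{lemma}\label{meanfield}
Let $0\ne\xi\in\K$ vanish on $D$. Let $w=a\,dz$, where $a\in C_c^\infty(Q)$ and $Q$ is a positively oriented box disjoint from $D$. Then
\[
\xi+dw+\Lambda_D(s)\in\K,\qquad s=-\int w\wedge\xi .
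\]
\end{lemma}

\begin{proof}
Compose three collapses \eqref{C1} to get a map $F_\ell$, supported in $Q$, which equals $(g_\ell(x),g_\ell(y),g_\ell(z))$ on a fixed neighborhood of $\supp a$. Let $\xi_\ell=F_\ell^*\xi$. Enumerate the points $X_i=(q_i,z_i)$ of the lattice $\ell(\Z+\frac12)^2\times\ell\Z$ at which $a\neq0$. Let $P_i$ be the plate with coordinates
\[
p^i=((x,y)-q_i)/\ell,\qquad t^i=(z-z_i)/\ell+\tfrac12 .
\]
These plates are disjoint. Near $\supp a$, in the slab $|z-z_i|\le\ell/3$, we have
\begin{equation}\label{slab}
\xi_\ell=\xi_{12}\big(g_\ell(x),g_\ell(y),z_i\big)\,g_\ell'(x)\,g_\ell'(y)\,dx\wedge dy .
\end{equation}
So $\xi_\ell$ is straight in $P_i$. Its flux $\Phi_i$ is the integral of $\xi$ over the horizontal square of side $\ell$ centered at $X_i$. Choose nonzero rational numbers $\Gamma_i$ with $|\Gamma_i-\ell a(X_i)|\le\ell^2$. Then
\[
s_\ell:=-\sum_i\Gamma_i\Phi_i\to s\qquad\text{as }\ell\to0 .
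\]

\emph{The limit $N\to\infty$.} Fix $\ell$. By Lemma \ref{create}, $\xi_\ell+s_\ell\,d\varrho_{S'}\in\K$. This field is straight in $S$, with flux $s_\ell$. Let $N$ be a common denominator of the $\Gamma_i$. As in \eqref{split}, divide $S$ into $N$ plates and $P_i$ into $N|\Gamma_i|$ plates, reversed if $\Gamma_i<0$. The sum of all the fluxes is $N(s_\ell+\sum_i\Gamma_i\Phi_i)=0$. By Lemma \ref{link} we may add on each of these plates a filament of strength $1/N$. Letting $N\to\infty$ through common denominators, \eqref{split} gives
\[
\xi_\ell+\sum_i\Gamma_i\,d\varrho_{P_i}+\Lambda_D(s_\ell)\in\K .
\]

\emph{The limit $\ell\to0$.} The last sum is not bounded as $\ell\to0$, so we first let neighboring filaments overlap and cancel. Take $\theta\in C_c^\infty((-\frac34,\frac34)^2)$, equal to $1$ on $[-\frac14,\frac14]^2$, whose integer translates sum to $1$. Set
\[
w_\ell=\sum_i\frac{\Gamma_i}{\ell}\,\theta(p^i)\,g'(t^i)\,1_{[1/4,3/4]}(t^i)\,dz .
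\]
The difference $w_\ell-\sum_i\Gamma_i\varrho_{P_i}$ is a multiple of $dz$. By \eqref{slab}, $\xi_\ell$ vanishes near its support, so the exterior product of the whole field with $dz$ is zero there. Lemma \ref{integral} yields
\[
\xi_\ell+dw_\ell+\Lambda_D(s_\ell)\in\K .
\]
The coefficients $\Gamma_i/\ell$ at neighboring points differ by $O(\ell)$, and the translates of $\theta$ sum to $1$. Hence $dw_\ell$ is bounded. Since $w_\ell\to w$ weakly and $\xi_\ell\wto\xi$, the claim follows.
\end{proof}

\begin{theorem}\label{stable}
If a stable set $\K$ contains a field $\xi_0\neq0$, then it contains every field $\xi_1$ compatible with $\xi_0$.
\end{theorem}

\begin{proof}
Let $w$ be as in \eqref{compatible}, and let $F_\lambda$ be the collapse along a short arc. Since $F_\lambda$ has degree one, \eqref{compatible} also holds for $F_\lambda^*\xi_0$, $F_\lambda^*\xi_1$, $F_\lambda^*w$. Moreover $F_\lambda^*\xi_0\in\K$ and $F_\lambda^*\xi_1\wto\xi_1$. So we may assume that $\xi_0$ and $\xi_1$ vanish on a common ball. There $w$ is closed, and after subtracting an exact form it vanishes on a smaller ball.

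By a partition of unity $w=w_1+\dots+w_n$, where each $w_j$ has the form required in Lemma \ref{meanfield} and all the boxes avoid a still smaller ball. Inside this ball choose disjoint balls $D_1,\dots,D_n$. Applying Lemma \ref{meanfield} $n$ times we get
\[
\xi_1+\sum_j\Lambda_{D_j}(s_j)\in\K,\qquad s_j=-\int w_j\wedge\Big(\xi_0+\sum_{i<j}dw_i\Big).
\]
We have $w_j\wedge dw_j=0$ and $\int w_j\wedge dw_i=\int w_i\wedge dw_j$. Therefore
\[
\sum_js_j=-\int w\wedge\xi_0-\frac12\int w\wedge dw=-\frac12\int w\wedge(\xi_0+\xi_1)=0 .
\]

It remains to remove the links. Let $S_j,S_j'$ be the plates in $D_j$, and let $\hat S_j\subset S_j$ be the plate with coordinates $(2p,t)$. On $\hat S_j$ we have $d\varrho_{S_j}=0$, so the field is straight there, with flux $s_j$. By Lemma \ref{link} we may subtract $\sum_jd\varrho_{\hat S_j}$.

Next, in $S_j$ we have $\varrho_{S_j}-\varrho_{\hat S_j}=(\kappa(p)-\kappa(2p))g'(t)\,dt$. The support of this form does not meet that of $d\varrho_{S_j'}$, so its differential can be removed by Lemma \ref{integral}. The same lemma then removes $s_j\,d\varrho_{S_j'}$, and we are left with $\xi_1$. If one of these intermediate fields is zero, then $\xi_1=0$ and we have already reached it.
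\end{proof}

\begin{theorem}\label{orbits}
Let $\xi_0\ne0$ and $\xi_1$ be cohomologous fields, and let $0<\alpha<1$. Then
\[
\inf_{\varphi\in\D_{\mu_0}}d_\alpha(\varphi_\sharp\xi_0,\xi_1)=0
\]
if and only if at least one of the following holds: $\xi_0$ is not exact; $\xi_0$ is exact and $\HH(\xi_0)=\HH(\xi_1)$; $\alpha\le1/2$.
\end{theorem}

\begin{proof}
In the first two cases, apply Theorem \ref{stable} to the closure of the orbit. For $\alpha>1/2$ we have $C^\alpha\subset H^{1/2}$, so the helicity of exact fields is continuous for $d_\alpha$. Since it is invariant, the condition is necessary.

It remains to approximate an exact $\xi_1$, in $d_{1/2}$, by fields of helicity $\HH(\xi_0)$. Take a nonzero cutoff $\chi$ in a positively oriented box, and set
\[
\beta=\chi\sum_{j=1}^n(n\lambda_j)^{-1/2}\big(\cos(\lambda_jz)\,dx\mp\sin(\lambda_jz)\,dy\big),\qquad\lambda_j=2^j\lambda,\quad\lambda\ge1 .
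\]
Since $\sum_j\lambda_j^{-1/2}\min(\lambda_jr,2)\le Cr^{1/2}$, we have $\|\beta\|_{C^{1/2}}\le Cn^{-1/2}$. For fixed $n$ and $\lambda\to\infty$ the oscillating terms disappear from the helicity, and
\[
\HH(\xi_1+\tau\,d\beta)\to\HH(\xi_1)\pm\tau^2\int\chi^2\,dx\,dy\,dz .
\]
So for a suitable sign and large $\lambda$, the value $\HH(\xi_0)$ is attained at some $\tau$ which is bounded independently of $n$. Let $n\to\infty$.
\end{proof}

\begin{remark}\label{sharp}
The restriction $\alpha<1$ cannot be dropped, since the theorem is false for the $L^2$ norm of the field. Let $\xi_0=\xi'+\xi''$, with exact summands which have disjoint supports and helicities $1$ and $-1$. Arnold's inequality \cite[Chapter III]{AK} gives
\[
\|\varphi_\sharp\xi_0\|_{L^2}^2\ge\|\varphi_\sharp\xi'\|_{L^2}^2\ge c\,|\HH(\xi')|=c>0 .
\]
Thus $0$ is not in the $L^2$ closure of the orbit, although $\HH(\xi_0)=0$.
\end{remark}

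\section{Controllability of the 3D MHD equations}\label{seccontrol}

\subsection{Local well posedness and a fast regime}

Now $M=\T^3$. A \emph{state} is a pair $W=(v,B)$ of smooth divergence free fields. A \emph{control} is a force which is smooth in space, piecewise smooth in time, and supported in $\OO$.

We recall the classical local theory, valid for all $\nu,\eta\ge0$; see \cite{ST,Schmidt} and the energy method of \cite[Chapter 2]{Majda}. For every state and control, \eqref{mhd} has a unique smooth solution, which can be continued as long as its $H^3$ norm stays bounded. On compact intervals of existence it depends continuously on the initial state in $C^\infty$. For integers $k\ge3$,
\begin{equation}\label{energy}
\frac{d}{dt}\|W\|_{H^k}\le C_k\|W\|_{H^3}\|W\|_{H^k}+\|f\|_{H^k}.
\end{equation}

We write $W\xrightarrow{t}W'$ if there are controls and times $t_n\to t$ such that the corresponding solutions starting from $W$ exist on $[0,t_n]$, and their values at $t_n$ converge to $W'$ in $C^\infty$. This relation is closed with respect to $(t,W')$. By continuous dependence, $W\xrightarrow{t}W'$ and $W'\xrightarrow{t'}W''$ imply $W\xrightarrow{t+t'}W''$.

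\begin{lemma}\label{fast}
Let $\bar v(s)$, $s\in[0,1]$, be a smooth solution of the Euler equations with a control $\bar f$, and let $\Phi_s$ be its flow. Let $w$ be a smooth divergence free solution of
\begin{equation}\label{lin}
\partial_sw+(\bar v\cdot\nabla)w+(w\cdot\nabla)\bar v+\nabla q=\nu\Delta\bar v+h,
\end{equation}
where $h$ is a control. For small $\tau>0$, the solution of \eqref{mhd} with initial state $(\bar v(0)/\tau+w(0),B_0)$ and control $\tau^{-2}\bar f(t/\tau)+\tau^{-1}h(t/\tau)$ exists on $[0,\tau]$. As $\tau\to0$,
\[
\big(v(\tau)-\bar v(1)/\tau,\ B(\tau)\big)\to\big(w(1),(\Phi_1)_\sharp B_0\big)\quad\text{in }C^\infty .
\]
\end{lemma}

\begin{proof}
Set $t=\tau s$, $v=\bar v(s)/\tau+u(s)$ and $B=b(s)$. Then
\begin{align*}
\partial_su+(\bar v\cdot\nabla)u+(u\cdot\nabla)\bar v+\nabla q-\nu\Delta\bar v-h&=\tau\big[(b\cdot\nabla)b-(u\cdot\nabla)u+\nu\Delta u\big],\\
\partial_sb+(\bar v\cdot\nabla)b-(b\cdot\nabla)\bar v&=\tau\big[(b\cdot\nabla)u-(u\cdot\nabla)b+\eta\Delta b\big].
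\end{align*}
The terms in brackets are those of \eqref{mhd}, so they are estimated as in \eqref{energy}. With $Y_k=\|(u,b)\|_{H^k}$ we obtain
\[
Y_k'\le C_k(1+Y_k)+C_k\tau Y_3Y_k .
\]
For small $\tau$ this bounds $Y_3$ on $[0,1]$, and then every $Y_k$, uniformly in $\tau$. The right hand sides are thus $O(\tau)$ in every $H^k$. The energy estimate for the linear equations on the left gives the convergence.
\end{proof}

\subsection{Elementary motions}

We begin with the return method, arranged so that every particle comes back to its initial position.

\begin{lemma}\label{velocity}
For all $v_0,v_1,B$ we have $(v_0,B)\xrightarrow{0}(v_1,B)$.
\end{lemma}

\begin{proof}
Let $\mathcal{E}$ be the space of Leray projections $F-\nabla\Delta^{-1}\operatorname{div}F$ of fields $F\in C_c^\infty(\OO;\mathbb{R}^3)$. Outside $\supp F$, such a field is the gradient of a harmonic function. So a smooth path $\bar v(s)$ in a finite dimensional subspace of $\mathcal{E}$ solves the Euler equations with a control. Moreover $\Delta\bar v$ and $\operatorname{curl}\bar v$ are supported in $\OO$.

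At every $x\notin\OO$ the values of the fields of $\mathcal{E}$ span $\mathbb{R}^3$. Otherwise there is $e\ne0$ such that $\nabla\partial_eG(x-y)=0$ for all $y\in\OO$, where $G$ is the Green function of $\T^3$. By analyticity $\partial_eG$ would be constant away from the origin, which is false.

Consider the group generated by the flows of the fields of $\mathcal{E}$. The points whose orbit meets $\OO$ form a nonempty open set. Any other orbit is open, by the spanning property. Since $\T^3$ is connected, every orbit meets $\OO$.

By compactness there are open sets $V_1,\dots,V_n$ covering $\T^3$, each of which is mapped into $\OO$ by an element of the group. For each $j$ in turn, run the corresponding flows, pause during a time interval $J_j$, and run them backwards. With smooth time parametrizations we get a path $\bar v$ as above such that
\[
\bar v(0)=\bar v(1)=0,\qquad\Phi_1=\mathrm{id},\qquad\Phi_s(V_j)\subset\OO\quad\text{for }s\in J_j .
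\]

Take a partition of unity $\chi_j$ subordinate to $V_j$, and functions $\theta_j(s)$ which pass from $0$ to $1$ within $J_j$. Identifying vector fields with $1$-forms, let $w(s)$ be the Leray projection of
\[
(\Phi_s^{-1})^*\Big(v_0+\sum_j\theta_j(s)\chi_j\,(v_1-v_0)\Big).
\]
Then $w(0)=v_0$ and $w(1)=v_1$. Up to an exact form, $(\partial_s+L_{\bar v})w$ is supported in $\OO$. Furthermore
\[
(\bar v\cdot\nabla)w+(w\cdot\nabla)\bar v=L_{\bar v}w+i_w\,d\bar v,
\]
and the last term is supported in $\OO$. Hence $w$ solves \eqref{lin} for some control $h$, and Lemma \ref{fast} applies.
\end{proof}

\begin{lemma}\label{stir}
For all $v_0,v_1,B$ and all $\varphi\in\D_{\mu_0}$ we have $(v_0,B)\xrightarrow{0}(v_1,\varphi_\sharp B)$.
\end{lemma}

\begin{proof}
Let $\zeta=e\cos(2\pi n\cdot x+c)$, with $n\in\Z^3$ and $e\cdot n=0$. This is a stationary solution of the unforced Euler equations. Use Lemma \ref{velocity} to pass to $(\zeta/\tau,B)$, let the system evolve freely for a time $\tau$, and use Lemma \ref{velocity} again. We get $(v_0,B)\xrightarrow{\tau}(v_1,B^\tau)$, where $B^\tau\to(\exp\zeta)_\sharp B$ by Lemma \ref{fast} with $\bar v=\zeta$ and $\bar f=h=0$. So the claim holds for $\varphi=\exp\zeta$.

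The diffeomorphisms for which the claim holds form a set which is closed under composition and under $C^\infty$ limits. By the Trotter formula, this set contains the flows of all divergence free trigonometric polynomials. It then contains the flows of all smooth divergence free fields, autonomous or not. By Moser's theorem it is all of $\D_{\mu_0}$.
\end{proof}

\begin{lemma}\label{hold}
For all $B_0$ and $t\ge0$ we have $(0,B_0)\xrightarrow{t}(0,e^{\eta t\Delta}B_0)$.
\end{lemma}

\begin{proof}
Let the system evolve freely from $(0,B_0)$, but reset $v$ to zero at the times $t/n,2t/n,\dots,t$. If this evolution exists up to time $t$, its final state $W_n$ satisfies $(0,B_0)\xrightarrow{t}W_n$ by Lemma \ref{velocity}.

As long as $\|W\|_{H^3}\le\|B_0\|_{H^3}+1$, estimate \eqref{energy} bounds every $H^k$ norm independently of $n$, because resetting does not increase the norms. Then $\partial_tv$ is bounded in every $H^k$, and so $\|v\|_{H^k}\le C_k/n$. Thus $B$ solves the heat equation with a source $O(1/n)$, and
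\[
\|B(s)-e^{\eta s\Delta}B_0\|_{H^k}\le C_k/n .
\]
For large $n$ these estimates improve the assumed $H^3$ bound, which therefore holds up to time $t$. They also show that $W_n\to(0,e^{\eta t\Delta}B_0)$.
\end{proof}

\subsection{Controllability result}

\begin{theorem}\label{main}
Let $\nu\ge0$, $T>0$, $k\in\mathbb{N}$, and let $\OO\subset\T^3$ be a nonempty open set. Let $(v_0,B_0)$ and $(v_1,B_1)$ be states such that $B_0\neq0$ and $\int B_0=\int B_1$.

i) If $\eta>0$, then for every $\epsilon>0$ there is a control for which the solution of \eqref{mhd} is smooth on $[0,T]$ and
\[
\|v(T)-v_1\|_{H^k}+\|B(T)-B_1\|_{H^k}<\epsilon .
\]

ii) Let $\eta=0$ and $0<\alpha<1$. Controls for which the solution is smooth on $[0,T]$ and
\[
\|v(T)-v_1\|_{H^k}+d_\alpha(B(T),B_1)<\epsilon
\]
exist for every $\epsilon>0$ if and only if at least one of the following holds: $\int B_0\ne0$; $\int B_0=0$ and $\HH(B_0)=\HH(B_1)$; $\alpha\le1/2$.
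\end{theorem}

\begin{proof}
The necessity in ii) follows from \eqref{frozen} and Theorem \ref{orbits}. For the rest we choose $t_0\in[0,T)$ and $\varphi\in\D_{\mu_0}$ so that
\[
B^*=e^{\eta t_0\Delta}\,\varphi_\sharp\, e^{\eta(T-t_0)\Delta}B_0
\]
is within $\epsilon/2$ of $B_1$ in the relevant distance.

In case ii) take $t_0=0$, and take $\varphi$ from Theorem \ref{orbits}. In case i) take $t_0>0$ so small that $\|e^{\eta t_0\Delta}B_1-B_1\|_{H^k}<\epsilon/4$. The field $e^{\eta(T-t_0)\Delta}B_0$ is nonzero and has the same mean as $B_1$. By Theorem \ref{orbits} with $\alpha=1/2$, its push-forwards come arbitrarily close to $B_1$ in $H^{-1}$. Since $e^{\eta t_0\Delta}$ is bounded from $H^{-1}$ to $H^k$, a suitable $\varphi$ exists.

Let $0\le s<T-t_0$. Applying Lemmas \ref{velocity}, \ref{hold}, \ref{stir}, \ref{hold} and \ref{velocity}, in this order, we get
\[
(v_0,B_0)\xrightarrow{\,s+t_0\,}\big(v_1,\ e^{\eta t_0\Delta}\varphi_\sharp e^{\eta s\Delta}B_0\big).
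\]
Let $s\uparrow T-t_0$. We find controls and times $t_n<T$, $t_n\to T$, such that the states at time $t_n$ converge to $(v_1,B^*)$ in $C^\infty$. Continue with $f=0$ on $[t_n,T]$. By \eqref{energy}, for large $n$ the solution exists up to $T$, and its final state still converges to $(v_1,B^*)$.
\end{proof}

\begin{remark}
By \eqref{frozen} and Remark \ref{sharp}, the distance $d_\alpha$ in ii) cannot be replaced by the $L^2$ norm of $B$. The proof gives no bound on the size of the control, and it does not cover domains with walls.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AK} V. I. Arnold, B. A. Khesin, \emph{Topological Methods in Hydrodynamics}, Springer, 1998.

\bibitem{Badra} M. Badra, Local controllability to trajectories of the magnetohydrodynamic equations, \emph{J. Math. Fluid Mech.} 16 (2014).

\bibitem{BHPS} V. Barbu, T. Hav\^arneanu, C. Popa, S. S. Sritharan, Exact controllability for the magnetohydrodynamic equations, \emph{Comm. Pure Appl. Math.} 56 (2003).

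\bibitem{BCF} H. Bessaih, M. Coghi, F. Flandoli, Mean field limit of interacting filaments for 3D Euler equations, \emph{J. Stat. Phys.} 174 (2019).

\bibitem{CCT} R. Cardona, J. Chaidez, F. Torres de Lizaur, On dynamical invariants of coadjoint orbits of 3D volume-preserving diffeomorphisms, arXiv:2510.12606.

\bibitem{Coron} J.-M. Coron, On the controllability of 2-D incompressible perfect fluids, \emph{J. Math. Pures Appl.} 75 (1996).

\bibitem{CF} J.-M. Coron, A. V. Fursikov, Global exact controllability of the 2D Navier--Stokes equations on a manifold without boundary, \emph{Russian J. Math. Phys.} 4 (1996).

\bibitem{EPT} A. Enciso, D. Peralta-Salas, F. Torres de Lizaur, Helicity is the only integral invariant of volume-preserving transformations, \emph{Proc. Natl. Acad. Sci. USA} 113 (2016).

\bibitem{FL} D. Faraco, S. Lindberg, Proof of Taylor's conjecture on magnetic helicity conservation, \emph{Comm. Math. Phys.} 373 (2020).

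\bibitem{FLS} D. Faraco, S. Lindberg, L. Sz\'ekelyhidi, Bounded solutions of ideal MHD with compact support in space-time, \emph{Arch. Ration. Mech. Anal.} 239 (2021).

\bibitem{FI} A. V. Fursikov, O. Yu. Imanuvilov, Exact controllability of the Navier--Stokes and Boussinesq equations, \emph{Russian Math. Surveys} 54 (1999).

\bibitem{Glass} O. Glass, Exact boundary controllability of 3-D Euler equation, \emph{ESAIM Control Optim. Calc. Var.} 5 (2000).

\bibitem{Hirsch} M. W. Hirsch, \emph{Differential Topology}, Springer, 1976.

\bibitem{KPY} B. Khesin, D. Peralta-Salas, C. Yang, The helicity uniqueness conjecture in 3D hydrodynamics, \emph{Trans. Amer. Math. Soc.} 375 (2022).

\bibitem{Kud} E. A. Kudryavtseva, Helicity is the only invariant of incompressible flows whose derivative is continuous in the $C^1$ topology, \emph{Math. Notes} 99 (2016).

\bibitem{KNV} I. Kukavica, M. Novack, V. Vicol, Exact boundary controllability for the ideal magneto-hydrodynamic equations, \emph{J. Differential Equations} 318 (2022).

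\bibitem{LRS} C. E. Laing, R. L. Ricca, D. W. Sumners, Conservation of writhe helicity under anti-parallel reconnection, \emph{Sci. Rep.} 5 (2015).

\bibitem{Lions} J.-L. Lions, Exact controllability for distributed systems. Some trends and some problems, in \emph{Applied and Industrial Mathematics}, Kluwer, 1991.

\bibitem{Majda} A. Majda, \emph{Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables}, Springer, 1984.

\bibitem{Moser} J. Moser, On the volume elements on a manifold, \emph{Trans. Amer. Math. Soc.} 120 (1965).

\bibitem{Ner} V. Nersesyan, Approximate controllability of Lagrangian trajectories of the 3D Navier--Stokes system by a finite-dimensional force, \emph{Nonlinearity} 28 (2015).

\bibitem{Palais} R. S. Palais, Extending diffeomorphisms, \emph{Proc. Amer. Math. Soc.} 11 (1960).

\bibitem{RW1} M. Rissel, Y.-G. Wang, Global exact controllability of ideal incompressible magnetohydrodynamic flows through a planar duct, \emph{ESAIM Control Optim. Calc. Var.} 27 (2021).

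\bibitem{RW2} M. Rissel, Y.-G. Wang, Small-time global approximate controllability for incompressible MHD with coupled Navier slip boundary conditions, \emph{J. Math. Pures Appl.} (2024).

\bibitem{Schmidt} P. G. Schmidt, On a magnetohydrodynamic problem of Euler type, \emph{J. Differential Equations} 74 (1988).

\bibitem{ST} M. Sermange, R. Temam, Some mathematical questions related to the MHD equations, \emph{Comm. Pure Appl. Math.} 36 (1983).

\bibitem{Shn} A. I. Shnirelman, Lattice theory and flows of ideal incompressible fluid, \emph{Russian J. Math. Phys.} 1 (1993).

\bibitem{Taylor} J. B. Taylor, Relaxation of toroidal plasma and generation of reverse magnetic fields, \emph{Phys. Rev. Lett.} 33 (1974).

\bibitem{Zel} Ya. B. Zeldovich, The magnetic field in the two-dimensional motion of a conducting turbulent liquid, \emph{Sov. Phys. JETP} 4 (1957).

\end{thebibliography}

\end{document}
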